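\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ex}{\mathbb E}
\newcommand{\av}{\mathsf A}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}

\title{Sampling Edge Colorings of Multigraphs\\ down to the Fractional Chromatic Index}
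\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that Kempe dynamics on the proper $q$-edge-colorings of an $n$-vertex multigraph mixes in polynomial time whenever $q$ exceeds the fractional chromatic index by a factor $1+\eps$ and $q\ge C_\eps\log^2n$. Edge multiplicities are unrestricted, and the leading constant $1$ is optimal. As a corollary, we obtain an FPRAS for the number of colorings, and a sampler that recolors only one edge at a time. The best earlier bound for multigraphs of large maximum degree $\Delta$ was about $2.74\Delta$ colors, while the fractional chromatic index lies between $\Delta$ and $3\Delta/2$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An edge coloring splits a graph into matchings. For simple graphs, the number of colors required is $\Delta$ or $\Delta+1$. Multigraphs, which are the natural setting for timetabling and switch scheduling, behave differently: a dense odd set of vertices can force as many as $3\Delta/2$ colors. Kahn~\cite{Kah96} proved that degrees and odd sets are asymptotically the only obstructions to the existence of a coloring. In this paper, we show that they are also the only obstructions to sampling one uniformly, provided that the number of colors is at least polylogarithmic in the number of vertices.

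Let $G=(V,E)$ be a finite loopless multigraph with $n\ge2$ vertices, $m$ edges, and maximum degree $\Delta$. Parallel edges are regarded as distinct, and two distinct edges are \emph{adjacent} if they share an end. A \emph{coloring} is a map $\sigma:E\to[q]$ that gives adjacent edges different colors. Write $\Omega=\Omega(G)$ for the set of colorings and $M_c=\sigma^{-1}(c)$ for the class of color $c$.

\begin{definition}[Fractional chromatic index~\cite{Edm65}]
With $E(S)$ denoting the set of edges inside $S\subseteq V$, put
\[
 \chi^*(G)=\max\Bigl\{\Delta,\ \max_{|S|\ge3\text{ odd}}\frac{2|E(S)|}{|S|-1}\Bigr\}.
\]
\end{definition}

Always $\Delta\le\chi^*(G)\le3\Delta/2$, and no coloring exists when $q<\chi^*(G)$.

\begin{example}[Multigraph models]\leavevmode
\begin{itemize}
\item \emph{Timetables.} If $G$ is bipartite, then $\chi^*=\Delta$. A coloring schedules prescribed numbers of meetings between teachers and classes in $q$ periods.
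\item \emph{Thick triangles.} A triangle with $\mu$ copies of each edge has $\Delta=2\mu$ and $\chi^*=3\mu$.
\item \emph{Populations of matchings.} Up to relabeling parallel edges, a coloring is a list of $q$ matchings that uses each edge of an underlying simple graph a prescribed number of times.
\end{itemize}
\end{example}

The simplest sampler is Glauber dynamics, which recolors one edge per step. It can be reducible even with $2\Delta-1$ colors; see~\cite{DKLP25}. The standard remedy is to exchange two colors along an alternating path or cycle.

\begin{definition}[Kempe dynamics]
From $\sigma$, choose an edge $e$ and a color $c$ uniformly at random. With probability $1/2$, exchange the colors $\sigma_e$ and $c$ on the component of $M_{\sigma_e}\cup M_c$ containing $e$. Otherwise stay at $\sigma$.
\end{definition}

Carlson, Chen, Feng, and Vigoda~\cite{CCFV26} asked whether edge colorings can be sampled with fewer than $2\Delta$ colors. For multigraphs, the best bound we know of is well above $2\Delta$. It comes from applying the following theorem to the line graph, whose maximum degree is at most $2\Delta-2$.

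\begin{theorem}[Yang~{\cite[Theorem~1]{Yan26}}]
For every $\eps>0$ and all sufficiently large $D$, Glauber dynamics for the proper vertex $q$-colorings of an $m$-vertex graph of maximum degree at most $D$ has spectral gap $\Omega_\eps(1/m)$ whenever $q\ge(1+1/\mathrm e+\eps)D$.
\end{theorem}

This gives $q\ge(2+2/\mathrm e+o(1))\Delta\approx2.74\Delta$. For simple graphs, Haqi~\cite{Haq26} reached $2\Delta+3$, using the fact that their line graphs have least eigenvalue at least $-2$. That fact fails for multigraphs: a four-cycle with multiplicity $\mu$ gives the eigenvalue $-\mu-1$. Parallel edges thus create two difficulties. The threshold depends on odd sets, and a single color class behaves like a monomer--dimer model whose activities can be large. Our main result handles both.

\begin{theorem}[Rapid mixing down to the fractional chromatic index]\label{thm:main}
For every $\eps\in(0,1)$ there is a constant $C_\eps$ with the following property. Suppose that $m\ge1$ and
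\begin{equation}\label{eq:hyp}
 \chi^*(G)\le(1-\eps)q,\qquad q\ge C_\eps\log^2n,
\end{equation}
and put $N=nq$. Then $\Omega\ne\varnothing$, Kempe dynamics is irreducible, and for $0<\xi<1/2$,
\[
 t_{\rm rel}\le N^8,\qquad
 t_{\rm mix}(\xi)\le\bigl\lceil N^8\bigl(m\log q+\log(1/\xi)\bigr)\bigr\rceil.
\]
\end{theorem}

\begin{remark}
For multigraphs with $\Delta=\omega(\log^2n)$, the theorem gives rapid mixing with $(1+o(1))\chi'(G)$ colors, where $\chi'$ is the chromatic index. It does not cover $q<C_\eps\log^2n$. We have not optimized $C_\eps$ or the exponent $8$.
\end{remark}

In \emph{continuous-time Glauber dynamics}, each edge proposes a uniform color at rate one and takes it if the result is a coloring. Although this chain may be reducible, it suffices for sampling.

\begin{corollary}[Sampling and counting]\label{cor:main}
Assume \eqref{eq:hyp}. There is $t=O_\eps(\log N)$ such that the following hold.
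\begin{enumerate}[label=(\roman*)]
\item \emph{Warm starts.} From any law with density at most $N^{10}$ relative to the uniform law, Glauber dynamics run for time $t$ is within total variation distance $N^{-18}$ of uniform.
\item \emph{Edge-by-edge sampling.} Insert the edges in any order. Give each new edge a uniform legal color, failing if there is none, and then run Glauber dynamics for time $t$. The output is within distance $N^{-17}$ of uniform. The expected number of proposals is $O_\eps(m^2\log N)$.
\item \emph{Counting.} There is a randomized algorithm that estimates $|\Omega|$ within a factor $1\pm\xi$, with probability at least $3/4$, in time polynomial in $N$ and $1/\xi$.
\end{enumerate}
\end{corollary}

Corollary~\ref{cor:main} is proved in Appendix~\ref{app:cor}.

\subsection{Proof overview}\label{sec:overview}

Our starting point is the approach of Chen, Chen, and Zhang~\cite{CCZ26} to degree-free spectral independence. A long alternating path changes many edges but affects the occupied degrees only at its two ends. They therefore first control observables at vertices. They then pass to an edge $uv$ through a surrogate, which for matchings is a multiple of the indicator that $u$ and $v$ are both unmatched.

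We apply this idea to all color classes at once. Summing the indicator over the colors gives
\[
 W_{uv}(\sigma)=\#\{c:\ M_c\text{ covers neither }u\text{ nor }v\}\qquad(u\ne v).
\]
We first use the two-ends property to show that Kempe dynamics quickly leaves the colorings in which some $W_{uv}$ is small. We then show that these vertex observables control the edges: where all of them are large, single-edge updates have positive curvature.

Inner products and norms refer to counting measure on $\Omega$. For colors $a\ne b$, an \emph{$ab$-path} is a component of $M_a\cup M_b$ that is a path with at least one edge. A \emph{flip} exchanges $a$ and $b$ on one $ab$-path. A \emph{move} changes the color of a single edge and yields a coloring; every move is a flip. Summing over unordered pairs, define
\[
 \cK(f)=\sum_{\text{flips }\{\sigma,\sigma'\}}\bigl(f(\sigma)-f(\sigma')\bigr)^2,\qquad
 \cE(f)=\frac1q\sum_{\text{moves }\{\sigma,\sigma'\}}\bigl(f(\sigma)-f(\sigma')\bigr)^2 .
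\]
Let $L$ be the symmetric matrix with $\langle f,Lf\rangle=\cE(f)$, so that $-L$ generates Glauber dynamics. We have $m\le N/2$, and each coloring admits at most $mq\le N^2/2$ flips. Hence
\begin{equation}\label{eq:crude}
 \cE(f)\le\cK(f)\le N^2\|f\|^2,\qquad \|L\|\le N.
\end{equation}

For a constant $\delta=\delta(\eps)>0$ fixed in Section~\ref{sec:vertices}, let
\[
 \cG=\{\sigma:W_{uv}\ge\delta q\text{ for all }u\ne v\},\qquad
 \cH=\{\sigma:W_{uv}\ge\delta q/2\text{ for all }u\ne v\}.
\]
We assume \eqref{eq:hyp} throughout. Since $\log N=\log n+\log q$, taking $C_\eps$ large ensures that $q/\log^2N$ exceeds any prescribed function of $\eps$. We use this without further comment.

\begin{lemma}[Vertex estimate]\label{lem:A}
For every $f:\Omega\to\mathbb R$,
\begin{equation}\tag{A}\label{eq:A}
 \|\one_{\Omega\setminus\cG}f\|^2\le N^{-100}\|f\|^2+N^3\cK(f).
\end{equation}
\end{lemma}

This is the only step that uses the odd-set condition; see Section~\ref{sec:vertices}.

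\begin{lemma}[Vertex-to-edge estimate]\label{lem:B}
There is $\gamma=\gamma(\delta)\in(0,1]$ such that every $f$ supported on $\cH$ satisfies
\begin{equation}\tag{B}\label{eq:B}
 \|Lf\|^2\ge\gamma\,\cE(f).
\end{equation}
\end{lemma}

The proof, in Section~\ref{sec:curvature}, views each color class as a monomer--dimer model and invokes the degree-free bound of~\cite{CCZ26}. If \eqref{eq:B} held for all $f$, it would give a spectral gap on each component of Glauber dynamics. Since it holds only on $\cH$, we use it to smooth functions for a time too short for them to leave $\cH$.

\begin{lemma}[Smoothing]\label{lem:C}
For every $g$ supported on $\cG$ there is $h:\Omega\to\mathbb R$ with
\begin{equation}\tag{C}\label{eq:C}
 \|h-g\|^2\le N\cE(g),\qquad \cK(h)\le N^{-54}\|g\|^2.
\end{equation}
\end{lemma}

This is deduced from \eqref{eq:B} in Section~\ref{sec:smoothing}. Together, \eqref{eq:A} and \eqref{eq:C} exclude a range of values for the spectral gap. That range is too wide for the gap to cross when a single edge is added.

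\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa(G)$ be the minimum of $\cK(f)$ over unit vectors $f$ orthogonal to the constants, with $\kappa(G)=\infty$ if $|\Omega|=1$.

\medskip\noindent\emph{A dichotomy.} We claim that
\begin{equation}\label{eq:dichotomy}
 \kappa(G)>N^{-6}\qquad\text{or}\qquad\kappa(G)<N^{-50}.
\end{equation}
Suppose $\kappa(G)\le N^{-6}$. Take a minimizer $f$ and put $g=\one_\cG f$. By \eqref{eq:A}, $\|f-g\|^2\le2N^{-3}$. By \eqref{eq:crude}, $\cE(g)\le2\cE(f)+2N\|f-g\|^2\le5N^{-2}$. The function $h$ in \eqref{eq:C} therefore satisfies $\|h-f\|\le1/2$, so its distance from the constants is at least $1/2$. Hence $\kappa(G)\le4\cK(h)\le4N^{-54}$, proving \eqref{eq:dichotomy}.

\medskip\noindent\emph{Adding an edge.} Deleting edges preserves \eqref{eq:hyp}. We show by induction on $m$ that $\Omega(G)\ne\varnothing$ and $\kappa(G)>N^{-6}$. The case $m=0$ is trivial. Otherwise fix an edge $e$, and mark objects belonging to $G-e$ with a subscript $0$. Applying \eqref{eq:A} to a constant function on $\Omega_0$ shows that $\cG_0\ne\varnothing$. Colorings in $\cG_0$ extend to $e$, so $\Omega\ne\varnothing$.

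By \eqref{eq:dichotomy}, it remains to exclude a unit vector $f$ orthogonal to the constants with $\cK(f)<N^{-50}$. Given one, put $g=\one_\cG f$. Then \eqref{eq:A} and \eqref{eq:crude} give
\[
 \|f-g\|^2\le2N^{-47},\qquad \cK(g)\le N^{-44}.
\]
Write $(\tau,z)$ for the extension of $\tau\in\Omega_0$ that gives $e$ the color $z$. Let $F(\tau)$ be the average of $g$ over the extensions of $\tau$, and let $F(\tau)=0$ if there are none. Any two extensions of $\tau$ differ by a move, so
\[
 R:=\sum_{(\tau,z)\in\Omega}\bigl(g(\tau,z)-F(\tau)\bigr)^2\le\cK(g).
\]

Suppose that $\tau,\tau'\in\Omega_0$ differ by flipping an $ab$-path and that $F(\tau)\ne0$. Some extension of $\tau$ lies in $\cG$, so $\tau$ has an extension $(\tau,z)$ with $z\notin\{a,b\}$. Then $(\tau',z)$ is also a coloring, and it differs from $(\tau,z)$ by the same flip. Moreover,
\[
 |F(\tau)-F(\tau')|\le|F(\tau)-g(\tau,z)|+|g(\tau,z)-g(\tau',z)|+|g(\tau',z)-F(\tau')|.
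\]
Square and sum over the flips of $G-e$. Each flip of $G$ is used at most once, and each term of $R$ at most $N^2/2$ times. Thus $\cK_0(F)\le3\cK(g)+\frac32N^2R\le N^3\cK(g)$. By induction, there is a constant $\alpha$ with $\|F-\alpha\|^2\le N^9\cK(g)$. Consequently,
\[
 \|g-\alpha\|^2\le2R+2q\|F-\alpha\|^2\le N^{11}\cK(g)\le N^{-33}.
\]
This contradicts $\|f-\alpha\|\ge1$ and completes the induction.

\medskip\noindent\emph{Wrapping up.} Kempe dynamics is lazy and symmetric, and it performs each flip with probability at least $1/(2mq)\ge N^{-2}$. Its spectral gap is therefore at least $N^{-2}\kappa(G)\ge N^{-8}$. The mixing bound follows from \eqref{eq:mix} and $|\Omega|\le q^m$.
\end{proof}

\subsection{Related work}

Jerrum~\cite{Jer95} proved rapid mixing for vertex colorings with more than $2D$ colors, where $D$ is the maximum degree. The constant was lowered to $11/6$ by Vigoda~\cite{Vig00}, to $1.809$ by Carlson and Vigoda~\cite{CV25}, to $1.7408$ by Li and Oveis Gharan~\cite{LO26}, and to $1+1/\mathrm e$ by Yang~\cite{Yan26}; the last three bounds require large $D$. For edge colorings of simple graphs, Wang, Zhang, and Zhang~\cite{WZZ24} obtained $(2+o(1))\Delta$, which Haqi~\cite{Haq26} sharpened. On trees, $\Delta+1$ colors suffice~\cite{DHP20,CCFV26}.

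Kahn's theorem $\chi'=(1+o(1))\chi^*$ was proved by removing random matchings drawn from monomer--dimer distributions~\cite{Kah96,KK97}. It was made algorithmic in~\cite{SS08,IS20} and superseded, as an existence statement, by the proof of the Goldberg--Seymour conjecture~\cite{CJZ19}. These works produce a coloring without controlling its distribution. The argument in Section~\ref{sec:odd} is modeled on the bounds on monomer probabilities in~\cite{Kah96,KK97}. Here it must apply to the empirical distribution of $q$ matchings, which need not be a monomer--dimer law. The random exchange of alternating paths that we use in its place is essentially the crossover operation of Rabinovich, Sinclair, and Wigderson~\cite{RSW92}.

Inequalities such as \eqref{eq:B} are integrated Bochner inequalities~\cite{BCDP06,GJMPPS26}. The expansion into squares in Section~\ref{sec:single} appears in~\cite{Haq26}. The single-color operators, the hidden model with ghost colors, and the split into mean and variance parts in Section~\ref{sec:curvature} are due to Yang~\cite{Yan26}. We replace his hard-core model below uniqueness by a monomer--dimer model at arbitrary bounded activity, use a projection in place of his resolvent, and localize the argument to $\cH$. Section~\ref{sec:smoothing} uses Davies's exponential weights~\cite{Dav93}. Passing from an inequality that holds with high probability to a sampler along a sequence of measures is in the spirit of~\cite{HMRW25}. In our setting, \eqref{eq:A} upgrades the conclusion to a true spectral gap.

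\subsection{AI disclosure}
This paper, including its proofs, was written by an AI system. It has not been refereed.

\section{Preliminaries}

\subsection{Markov chains and quadratic forms}
A lazy, symmetric, irreducible chain on $\Omega$ has uniform stationary law. Its relaxation time $t_{\rm rel}$ is the reciprocal of its spectral gap. The number of steps needed to come within total variation distance $\xi$ of uniform from every start satisfies~\cite[Chapter~12]{LP17}
\begin{equation}\label{eq:mix}
 t_{\rm mix}(\xi)\le\lceil t_{\rm rel}\log(|\Omega|/\xi)\rceil.
\end{equation}
For $k$ numbers with mean $\bar a$, we have $\sum_{i<j}(a_i-a_j)^2=k\sum_i(a_i-\bar a)^2$. For a function on $\{0,1\}^k$ with mean $\bar f$, we have
\begin{equation}\label{eq:cube}
 \sum_x(f(x)-\bar f)^2\le\frac12\sum_{\text{edges }\{x,y\}}(f(x)-f(y))^2.
\end{equation}

\subsection{The monomer--dimer model}
Given positive activities $(\lambda_e)$, the monomer--dimer law $\nu$ assigns to a matching $I$ probability proportional to $\prod_{e\in I}\lambda_e$. For a function $F$ of the matching, put
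\[
 \cD_\nu(F)=\Ex_\nu\sum_{e\in I}\bigl(F(I)-F(I-e)\bigr)^2
 =\Ex_\nu\sum_{e\text{ addable to }I}\lambda_e\bigl(F(I+e)-F(I)\bigr)^2.
\]

\begin{theorem}[Degree-free Poincar\'e inequality]\label{thm:md}
For every $\Theta>0$ there is $A(\Theta)$ with the following property. If the activities of the edges joining any two given vertices of a multigraph sum to at most $\Theta$, then $\Var_\nu(F)\le A(\Theta)\cD_\nu(F)$ for all $F$.
\end{theorem}

For simple graphs with a common activity, this is the relaxation-time bound in~\cite[Corollary~5]{CCZ26}. Appendix~\ref{app:md} extends it to unequal activities and parallel edges.

\section{Missing colors at pairs of vertices}\label{sec:vertices}

We prove Lemma~\ref{lem:A} in two steps. First, a function with small Kempe energy is concentrated on colorings whose statistics are nearly unchanged by random flips. Second, every such coloring lies in $\cG$.

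Fix the constants
\begin{equation}\label{eq:scales}
 k=\lceil2/\eps\rceil,\qquad t_k=\frac{\eps}{20k^2},\qquad
 t_i=\frac{\eps^4t_{i+1}^2}{20000\,k^3}\quad(0\le i<k),\qquad\delta=t_0.
\end{equation}

\subsection{Balanced colorings}
Let $\phi$ be a function of a matching, and fix a coloring. For $a\ne b$, let $\phi_{ab}$ be the expectation of $\phi(M_a)$ after each $ab$-path is flipped independently with probability $1/2$. Put $\phi_{aa}=\phi(M_a)$ and
\[
 \av\phi=\frac1q\sum_a\phi(M_a),\qquad \av^*\phi=\frac1{q^2}\sum_{a,b}\phi_{ab}.
\]

\begin{lemma}\label{lem:balance}
Suppose $0\le\phi\le1$, and let $B$ be the set of colorings with $\av^*\phi-\av\phi>\delta$. Then, for every $f$,
\[
 \|\one_Bf\|^2\le2q\mathrm e^{-\delta^2q}\|f\|^2+\cK(f).
\]
\end{lemma}

\begin{proof}
For $j\in\mathbb Z_q$, let $\pi_j$ consist of the pairs $\{a,b\}$ of distinct colors with $a+b\equiv j\pmod q$. The pairs in $\pi_j$ are disjoint, and each pair belongs to exactly one $\pi_j$. By averaging, $B\subseteq\bigcup_jB_j$, where $B_j$ is the event
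\[
 \sum_{\{a,b\}\in\pi_j}\bigl(\phi_{ab}+\phi_{ba}-\phi(M_a)-\phi(M_b)\bigr)>\delta q.
\]
Fix $j$. The flips of $ab$-paths with $\{a,b\}\in\pi_j$ commute and preserve the set of these paths, so they partition $\Omega$ into hypercubes. Under the uniform law on one cube, the variables $\phi(M_a)+\phi(M_b)\in[0,2]$ are independent, with means $\phi_{ab}+\phi_{ba}$. There are at most $q/2$ of them. By Hoeffding's inequality, $B_j$ occupies at most a fraction $\mathrm e^{-\delta^2q}$ of the cube.

Let $\bar f$ be the mean of $f$ on the cube. Using $f^2\le2\bar f^2+2(f-\bar f)^2$ and \eqref{eq:cube}, we bound the sum of $f^2$ over the part of $B_j$ in the cube by
\[
 2\mathrm e^{-\delta^2q}\sum_{\text{cube}}f^2+\sum_{\text{cube edges}}(f(\sigma)-f(\sigma'))^2.
\]
Sum over the cubes and over $j$. Each flip occurs exactly once.
\end{proof}

For a matching, let $x_v$ indicate that $v$ is uncovered. For $v\ne w$, let $z_{vw}$ indicate that $v$ is matched to $w$. The \emph{tests} are the functions $x_ux_v$ (allowing $u=v$) and $x_uz_{vw}$. There are at most $n^3$ of them. A coloring is \emph{balanced} if $|\av^*\phi-\av\phi|\le\delta$ for every test $\phi$.

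\subsection{From balance to odd sets}\label{sec:odd}

\begin{lemma}\label{lem:odd}
Every balanced coloring lies in $\cG$.
\end{lemma}

\begin{proof}
Write $p_{uv}=\av(x_ux_v)=W_{uv}/q$. Since $\Delta\le(1-\eps)q$, we have $\av x_v\ge\eps$ for all $v$. Suppose that $p_{u_0v_0}\le\delta$ for some $u_0\ne v_0$. We will find a vertex set that violates $\chi^*\le(1-\eps)q$.

\medskip\noindent\emph{A triangle inequality.} For distinct $u,v,w$, we claim that
\begin{equation}\label{eq:triangle}
 p_{uw}\le\frac4\eps\,(p_{uv}+p_{vw}+2\delta).
\end{equation}
Take a color $a$ missing at $u$ and $w$, and a color $b$ missing at $v$. Suppose first that $a\ne b$. Each of the three vertices either misses both colors or is an end of an $ab$-path. After the random flips, it misses $a$ with probability at least $1/2$, and this event depends only on its own path. A path ending at $v$ has just one other end, so the event for at least one of $u,w$ is independent of the event for $v$. Thus $(x_ux_v)_{ab}+(x_wx_v)_{ab}\ge1/4$. This also holds when $a=b$. Averaging gives $\av^*(x_ux_v)+\av^*(x_wx_v)\ge\eps p_{uw}/4$, and balance yields \eqref{eq:triangle}.

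\medskip\noindent\emph{A separated set.} For $0\le i\le k$, let
\[
 S_i=\{u_0\}\cup\{v\ne u_0:p_{u_0v}\le t_i\}.
\]
By \eqref{eq:triangle}, distinct $u,v\in S_i$ satisfy $p_{uv}\le16t_i/\eps$. If $S_k$ contained $k$ vertices, inclusion--exclusion would show that the fraction of colors missing at one or more of them is at least
\[
 k\eps-\binom k2\frac{16t_k}\eps\ge2-0.4>1.
\]
Hence $2\le|S_0|\le\dots\le|S_k|<k$, and $S_i=S_{i+1}=:S$ for some $i<k$. Put $\alpha=16t_i/\eps$ and $\beta=\eps t_{i+1}/8$. Then
\begin{equation}\label{eq:separated}
 p_{uv}\le\alpha\quad(u,v\in S,\ u\ne v),\qquad p_{vw}\ge\beta\quad(v\in S,\ w\notin S).
\end{equation}
The second bound is immediate for $v=u_0$. For other $v$, \eqref{eq:triangle} gives $t_{i+1}<p_{u_0w}\le\frac4\eps(p_{vw}+3t_i)$, and $3t_i\le\eps t_{i+1}/8$.

\medskip\noindent\emph{Deficient vertices.} Call $v\in S$ \emph{deficient} in a matching if it is not matched to a vertex of $S$, and let $y_v$ indicate this. For distinct $u,v\in S$ and $\psi\in\{x_u,y_u\}$, we claim that
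\begin{equation}\label{eq:delete}
 \av^*(\psi x_v)\ge\frac\beta4\,\av(\psi y_v).
\end{equation}
Let $a$ be a color with $\psi(M_a)y_v(M_a)=1$. Note that $\psi$ depends only on the matching edge at $u$.

If $M_a$ does not cover $v$, then for every $b$, with probability at least $1/4$, no path containing $u$ or $v$ is flipped. Otherwise $M_a$ contains an edge joining $v$ to some $w\notin S$. At least $\beta q$ colors $b$ are missing at both $v$ and $w$. For each of them, this edge is an $ab$-path by itself, and it avoids $u$. With probability at least $1/4$, it is flipped and no path containing $u$ is flipped. In either case, $(\psi x_v)_{ab}\ge1/4$ for at least $\beta q$ colors $b$, proving \eqref{eq:delete}.

Taking $\psi=x_u$ gives $\av(x_uy_v)\le4(\alpha+\delta)/\beta\le8\alpha/\beta$. The function $x_uy_v=x_u-\sum_{w\in S\setminus\{v\}}x_uz_{vw}$ is a signed sum of fewer than $k$ tests. Applying \eqref{eq:delete} again, with $u$ and $v$ exchanged, gives
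\[
 \av(y_uy_v)\le\frac4\beta\av^*(x_uy_v)\le\frac4\beta\Bigl(\frac{8\alpha}\beta+k\delta\Bigr)\le\frac{36k\alpha}{\beta^2}.
\]
The fraction of color classes with two or more deficient vertices is therefore at most
\[
 \frac{18k^3\alpha}{\beta^2}=\frac{18432\,k^3t_i}{\eps^3t_{i+1}^2}<\eps.
\]

The number of deficient vertices has the parity of $|S|$. If $|S|$ is even, more than $(1-\eps)q$ classes cover $u_0$. If $|S|$ is odd, more than $(1-\eps)q$ classes contain $(|S|-1)/2$ edges of $E(S)$. Both conclusions contradict $\chi^*(G)\le(1-\eps)q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:A}]
Apply Lemma~\ref{lem:balance} to $\phi$ and $1-\phi$ for every test $\phi$. By Lemma~\ref{lem:odd},
\[
 \|\one_{\Omega\setminus\cG}f\|^2\le4n^3q\mathrm e^{-\delta^2q}\|f\|^2+2n^3\cK(f).
\]
This implies \eqref{eq:A}, because $q/\log N$ is large.
\end{proof}

\section{Vertex-to-edge estimate}\label{sec:curvature}

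In this section we prove Lemma~\ref{lem:B}. Fix $f$ supported on $\cH$, and write $\cE=\cE(f)$. The notation $\lesssim$ hides constants depending only on $\delta$.

Let $\Lambda_e(\sigma)$ be the set of colors not used on edges adjacent to $e$. If $e$ has ends $u,v$, then $|\Lambda_e|=W_{uv}+1$. A move changes each $W_{uv}$ by at most one.

\subsection{Single-color operators}\label{sec:single}
Define $L_c$ in the same way as $L$, keeping only the moves whose old or new color is $c$. Then $\sum_cL_c=2L$.

A \emph{square} $Q$ consists of four colorings $\sigma_{00},\sigma_{01},\sigma_{10},\sigma_{11}$ that agree outside two edges $e,e'$ and take all values in $\{a,b\}\times\{a',b'\}$ on them. Put
\[
 \nabla_Qf=f(\sigma_{00})-f(\sigma_{01})-f(\sigma_{10})+f(\sigma_{11}),\qquad
 \cQ=\frac1{q^2}\sum_Q(\nabla_Qf)^2.
\]

\begin{lemma}\label{lem:single}
We have
\[
 2\cQ\le\|Lf\|^2+4\cE,\qquad \sum_c\|L_cf\|^2\lesssim\|Lf\|^2+\cE/q.
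\]
\end{lemma}

\begin{proof}
Expand $\|Lf\|^2$ as $q^{-2}$ times a sum, over colorings $\sigma$ and ordered pairs of moves from $\sigma$, of the product of the two increments of $f$. There are three kinds of pairs.
\begin{enumerate}[label=(\alph*)]
\item The moves are on the same edge. These terms form a sum of squares.
\item The moves are on distinct edges and span a square $Q$. The products at the four corners of $Q$ add up to $(\nabla_Qf)^2$, so these terms total $2\cQ$.
\item The moves are on adjacent edges and have the same new color. Each move has at most $2\Delta\le2q$ such partners. The squared increments of all moves from all colorings sum to $2q\cE$, so these terms total at most $4\cE$ in absolute value.
\end{enumerate}
This proves the first inequality.

In the corresponding expansion of $\sum_c\|L_cf\|^2$, a pair is counted once for each color involved in both moves. This multiplicity is one in case (c). It is also one in case (a), except that it is two for identical moves. In case (b) it is $|\{a,b\}\cap\{a',b'\}|$ at every corner. Let $\cQ_2$ be the part of $\cQ$ with $\{a,b\}=\{a',b'\}$. Then
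\[
 \sum_c\|L_cf\|^2\le\|Lf\|^2+2\cE/q+2\cQ_2.
\]

Consider a square $Q$ that contributes a nonzero term to $\cQ_2$. Its edges $e,e'$ are not adjacent, and one of its corners lies in $\cH$. So there are at least $\delta q/4$ colors $z\in\Lambda_{e'}\setminus\{a,b\}$. For each of them, $\nabla_Qf$ is a signed sum of the second differences of two squares, obtained by replacing the pair on $e'$ with $\{a,z\}$ and with $\{z,b\}$. Each such square arises from at most two squares $Q$. Averaging over $z$ gives $\cQ_2\lesssim\cQ/q$. The first inequality now implies the second.
\end{proof}

\subsection{Hidden monomer--dimer models}\label{sec:hidden}
Fix a color $c$. A \emph{fiber} is a maximal set of colorings that agree outside a specified edge $e$. Its members $\sigma_z$ are indexed by their common list $\Lambda_e$. Consider the fibers with $c\in\Lambda_e$ and $k:=|\Lambda_e|-1\ge1$. For a function $u$, let $\bar u$ be the average of $u(\sigma_z)$ over $z\ne c$. Summing over these fibers, define the symmetric bilinear forms
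\begin{align*}
 \cM_c(u,u')&=\frac1q\sum_{\text{fibers}}k\,\bigl(u(\sigma_c)-\bar u\bigr)\bigl(u'(\sigma_c)-\bar u'\bigr),\\
 \cV_c(u,u')&=\frac1q\sum_{\text{fibers}}\sum_{z\ne c}\bigl(u(\sigma_z)-\bar u\bigr)\bigl(u'(\sigma_z)-\bar u'\bigr).
\end{align*}
Then $\langle L_cu,u'\rangle=\cM_c(u,u')+\cV_c(u,u')$.

If $\hat f$ is the mean of $f$ over a whole fiber, then $f(\sigma_c)-\bar f=\frac{k+1}k(f(\sigma_c)-\hat f)$. The fiber contributes $\frac{k+1}q\sum_z(f(\sigma_z)-\hat f)^2$ to $\cE$, and $\frac{k+1}{k}$ times as much to $\sum_c\cM_c(f,f)$. Since $\sum_cL_c=2L$, we obtain
\begin{equation}\label{eq:MV}
 \sum_c\cM_c(f,f)\ge\cE,\qquad\sum_c\cV_c(f,f)\le\cE.
\end{equation}

A \emph{background} is a coloring $\eta$ that does not use $c$. For a matching $I$, let $\eta^I$ be the coloring obtained by changing the edges of $I$ to color $c$. Put
\[
 k_e(\eta)=|\Lambda_e(\eta)|-1\ge1,\qquad w(\eta,I)=\prod_{e\in I}\frac1{k_e(\eta)},\qquad Z_\eta=\sum_Iw(\eta,I).
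\]
Then $\nu_\eta=w(\eta,\cdot)/Z_\eta$ is a monomer--dimer law.

Let $\sigma$ be a coloring and $I=M_c(\sigma)$. Its \emph{lifts} are the backgrounds $\eta$ with $\eta^I=\sigma$. A lift is specified by independently choosing a color in $\Lambda_e(\sigma)\setminus\{c\}$ for each $e\in I$, and there are $k_e(\eta)$ choices for $e$. Hence the weights $w(\eta,I)$ of the lifts sum to one whenever a lift exists. Every $\sigma\in\cH$ has a lift. Define
\[
 F_\eta(I)=f(\eta^I),\qquad g_\eta=F_\eta-\Ex_{\nu_\eta}F_\eta,\qquad
 u_c(\sigma)=\sum_{\text{lifts }\eta\text{ of }\sigma}w(\eta,I)\,g_\eta(I).
\]

Call $\eta$ \emph{roomy} if $k_e(\eta)\ge\delta q/4$ for all $e$. If $F_\eta\not\equiv0$, then $\eta$ differs from a coloring in $\cH$ only on a matching, so $k_e(\eta)\ge\delta q/2-2$ for all $e$. Thus $\eta$ and all backgrounds one move away from it are roomy. For roomy $\eta$, the activities of a class of parallel edges sum to at most $4\Delta/(\delta q)\le4/\delta$. Theorem~\ref{thm:md} therefore gives
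\begin{equation}\label{eq:hidden}
 \Var_{\nu_\eta}(F)\lesssim\cD_{\nu_\eta}(F)\qquad\text{for roomy $\eta$ and all $F$.}
\end{equation}

\begin{lemma}\label{lem:u}
We have $\cM_c(f,u_c)=\cM_c(f,f)$ and
\begin{equation}\label{eq:u}
 \|u_c\|^2\le\sum_\eta Z_\eta\Var_{\nu_\eta}(F_\eta)\lesssim\langle f,L_cf\rangle.
\end{equation}
\end{lemma}

\begin{proof}
Since $f$ vanishes on colorings without lifts, the function $r=f-u_c$ satisfies
\[
 r(\sigma)=\sum_{\text{lifts }\eta\text{ of }\sigma}w(\eta,I)\,\Ex_{\nu_\eta}F_\eta.
\]
In a fiber at $e$, the colorings $\sigma_z$ with $z\ne c$ share a class $I$ of color $c$, while $\sigma_c$ has class $I+e$. The lifts of $\sigma_c$ are exactly the lifts of the various $\sigma_z$, and $w(\eta,I+e)=w(\eta,I)/k$. Thus $r(\sigma_c)=\bar r$, and $\cM_c(f,r)=0$.

The first inequality in \eqref{eq:u} is Jensen's inequality. By \eqref{eq:hidden}, the middle expression is at most a constant times
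\[
 \sum_{\eta,I}w(\eta,I)\sum_{e\in I}\bigl(f(\eta^I)-f(\eta^{I-e})\bigr)^2.
\]
Each summand is the squared increment of a move that removes color $c$ from $e$. A move with nonzero increment receives total weight at most $1/k_e\le4/(\delta q)$. This gives the second inequality.
\end{proof}

The remaining estimate says that $u_c$ is insensitive to moves among the other colors.

\begin{lemma}[Background sensitivity]\label{lem:background}
We have $\sum_c\cV_c(u_c,u_c)\lesssim(\cQ+\cE)/q$.
\end{lemma}

We first deduce Lemma~\ref{lem:B}, and prove Lemma~\ref{lem:background} in Section~\ref{sec:background}.

\begin{proof}[Proof of Lemma~\ref{lem:B}]
By \eqref{eq:MV}, Lemma~\ref{lem:u}, and Cauchy--Schwarz,
\[
 \cE\le\sum_c\bigl(\langle L_cf,u_c\rangle-\cV_c(f,u_c)\bigr)
 \lesssim\cE^{1/2}\Bigl(\sum_c\|L_cf\|^2\Bigr)^{1/2}+\cE^{1/2}\Bigl(\sum_c\cV_c(u_c,u_c)\Bigr)^{1/2}.
\]
Lemmas~\ref{lem:single} and~\ref{lem:background} now give $\cE\lesssim\|Lf\|^2+\cE/q$. Since $q$ is large in terms of $\delta$, the last term can be absorbed.
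\end{proof}

\subsection{Proof of the background sensitivity bound}\label{sec:background}

\begin{proof}[Proof of Lemma~\ref{lem:background}]
Fix $c$. Call an ordered pair of backgrounds $(\eta,\eta')$ \emph{active} if they differ by a move and at least one of $F_\eta,F_{\eta'}$ is not identically zero. Both members of an active pair are roomy.

A fiber at $e$ contributes $\frac1{2kq}\sum_{z,z'\ne c}(u_c(\sigma_z)-u_c(\sigma_{z'}))^2$ to $\cV_c(u_c,u_c)$. No edge of $I=M_c(\sigma_z)$ is adjacent to $e$. Hence recoloring $e$ is a weight-preserving bijection $\eta\mapsto\eta'$ from the lifts of $\sigma_z$ to those of $\sigma_{z'}$, and $k=k_e(\eta)$. The triple $(\eta,\eta',I)$ determines the fiber and $z,z'$. By Jensen's inequality,
\[
 \cV_c(u_c,u_c)\lesssim\frac1{q^2}\sum_{\text{active }(\eta,\eta')}Z_\eta\,\Ex_{\nu_\eta}(g_\eta-g_{\eta'})^2.
\]
With $d=F_\eta-F_{\eta'}$, we have
\begin{equation}\label{eq:split}
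 \Ex_{\nu_\eta}(g_\eta-g_{\eta'})^2=\Var_{\nu_\eta}(d)+\bigl(\Ex_{\nu_\eta}F_{\eta'}-\Ex_{\nu_{\eta'}}F_{\eta'}\bigr)^2.
\end{equation}
We estimate the two terms separately.

\medskip\noindent\emph{Change of function.} Let $e$ be the edge on which $\eta$ and $\eta'$ differ. By \eqref{eq:hidden},
\[
 Z_\eta\Var_{\nu_\eta}(d)\lesssim\sum_Iw(\eta,I)\sum_{e'\in I}\bigl(d(I)-d(I-e')\bigr)^2.
\]
If $e\in I$, then $d(I)=0$, and only the term $e'=e$ survives. It equals $(f(\eta^{I-e})-f(\eta'^{\,I-e}))^2$ and has weight $w(\eta,I-e)/k_e(\eta)$. After summing over active pairs, each directed move receives total weight at most $4/(\delta q)$. These terms contribute $\lesssim\cE$ for each $c$, and hence $\lesssim q\cE$ in all.

If $e\notin I$, then $d(I)-d(I-e')=\pm\nabla_Qf$, where $Q$ is the square with corner $\eta^I$, colors $\{\eta_e,\eta'_e\}$ on $e$, and colors $\{c,\eta_{e'}\}$ on $e'$. Fixing $Q$, $c$, and this corner prescribes $\eta_{e'}$. So the relevant lifts have total weight at most $1/k_{e'}\le4/(\delta q)$. Each square has four corners and involves at most four colors. Summed over $c$, these terms contribute $\lesssim q^{-1}\sum_Q(\nabla_Qf)^2=q\cQ$.

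\medskip\noindent\emph{Change of measure.} Fix $\eta'$ with $F:=F_{\eta'}\not\equiv0$, and take expectations under $\nu_{\eta'}$. For each background $\eta$ obtained from $\eta'$ by a move on an edge $e(\eta)$, put
\[
 \rho_\eta(I)=\frac{w(\eta,I)}{w(\eta',I)}=\prod_{e'\in I}\frac{k_{e'}(\eta')}{k_{e'}(\eta)}.
\]
Only edges adjacent to $e(\eta)$ give factors different from one. There are at most two of them in $I$, and each factor is $1+O_\delta(1/q)$. Thus $1/2\le\rho_\eta\le2$. Writing $\alpha_\eta=\Cov(\rho_\eta,F)$, we get
\[
 Z_\eta\bigl(\Ex_{\nu_\eta}F-\Ex F\bigr)^2=Z_{\eta'}\frac{\alpha_\eta^2}{\Ex\rho_\eta}\le2Z_{\eta'}\alpha_\eta^2.
\]

Let $R=\sum_\eta\alpha_\eta\rho_\eta$. For a given edge $e'$, at most $2q^2$ backgrounds $\eta$ have $e(\eta)$ adjacent to $e'$. Cauchy--Schwarz gives
\[
 \bigl(R(I+e')-R(I)\bigr)^2\lesssim\sum_{\eta:\ e(\eta)\text{ adjacent to }e'}\alpha_\eta^2.
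\]
Each activity is at most $4/(\delta q)$, and each edge is adjacent to at most $2q$ others. The second formula for $\cD$ and \eqref{eq:hidden} therefore give $\Var R\lesssim\sum_\eta\alpha_\eta^2$. Since
\[
 \sum_\eta\alpha_\eta^2=\Cov(R,F)\le(\Var R\cdot\Var F)^{1/2},
\]
it follows that $\sum_\eta\alpha_\eta^2\lesssim\Var F$. Now sum over $\eta'$ and $c$ and use \eqref{eq:u}. The second term of \eqref{eq:split} contributes $\lesssim\cE$.

Altogether, $\sum_c\cV_c(u_c,u_c)\lesssim q^{-2}(q\cE+q\cQ+\cE)$, as required.
\end{proof}

\section{Smoothing by Glauber dynamics}\label{sec:smoothing}

We prove Lemma~\ref{lem:C} by running Glauber dynamics killed on leaving $\cH$. Let $g$ be supported on $\cG$, and put
\[
 L_\cH=\one_\cH L\one_\cH,\qquad h_s=\mathrm e^{-sL_\cH}g,\qquad t=40\gamma^{-1}\log N\le q.
\]
Each $h_s$ is supported on $\cH$.

\begin{lemma}[Leakage]\label{lem:leak}
For $0\le s\le t$, we have $\|\one_{\Omega\setminus\cH}Lh_s\|\le N^{-49}\|g\|$.
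\end{lemma}

\begin{proof}
Fix $u\ne v$, and put $\theta=\delta/(12t)\le1$ and $\psi=\theta\max\{0,\delta q-W_{uv}\}$. Write $y=\mathrm e^\psi h_s$. A move $\{\sigma,\sigma'\}$ contributes to $\langle\mathrm e^{2\psi}h_s,Lh_s\rangle$ the amount
\[
 \frac1q\bigl(y^2+y'^2-2\cosh(\psi-\psi')yy'\bigr)\ge-\frac1q\bigl(\cosh(\psi-\psi')-1\bigr)(y^2+y'^2),
\]
where primes denote values at $\sigma'$. At most $2q^2$ moves from a given coloring change $\psi$, each by at most $\theta$. Since $\cosh\theta-1\le\theta^2$,
\[
 \frac{\mathrm d}{\mathrm ds}\|y\|^2=-2\langle\mathrm e^{2\psi}h_s,Lh_s\rangle\le4q\theta^2\|y\|^2.
\]
As $\psi=0$ on $\cG$, we obtain $\|\mathrm e^\psi h_s\|^2\le\mathrm e^{4q\theta^2t}\|g\|^2$.

Let $\partial$ be the set of colorings in $\cH$ from which some move leaves $\cH$. Each of them has $W_{uv}\le2\delta q/3$ for some pair, and for that pair $\psi\ge\theta\delta q/3$. Summing over pairs gives
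\[
 \|\one_\partial h_s\|^2\le n^2\exp\Bigl(4q\theta^2t-\frac{2\theta\delta q}3\Bigr)\|g\|^2
 =n^2\exp\Bigl(-\frac{\delta^2q}{36t}\Bigr)\|g\|^2\le N^{-100}\|g\|^2.
\]
The last step uses that $q/\log^2N$ is large. Finally, $\one_{\Omega\setminus\cH}Lh_s=\one_{\Omega\setminus\cH}L\one_\partial h_s$ and $\|L\|\le N$.
\end{proof}

\begin{lemma}[Simulating flips]\label{lem:route}
If $h$ is supported on $\cH$, then $\cK(h)\le N^6\cE(h)$.
\end{lemma}

\begin{proof}
Only flips with an end $\sigma\in\cH$ contribute to $\cK(h)$. We fix a route of moves for each of them. Let the path be $e_1,\dots,e_r$, with colors $a,b$ and $\sigma(e_1)=a$. Choose colors $z_i\notin\{a,b\}$ such that $z_i$ is missing at both ends of $e_i$ in $\sigma$ and $z_i\ne z_{i-1}$. To \emph{park} $e_i$ is to give it the color $z_i$.

First park $e_1$. Then, for $i=1,\dots,r$, park $e_{i+1}$ if it exists, and give $e_i$ its flipped color. At most two consecutive edges are parked at any time. When $e_i$ receives its flipped color, $e_{i+1}$ is parked and $e_{i-1}$ has the other color in $\{a,b\}$. So every step is a move. The route has at most $2n$ steps and repeats no coloring.

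Given a coloring on a route, we can recover the route from the ordered pair $(a,b)$, the first vertex of the path, and the set of parked edges. Indeed, the parked edges together with the edges colored $a$ or $b$ form $M_a(\sigma)\cup M_b(\sigma)$, which identifies the path and hence $\sigma$. There are at most $q^2n(m+1)^2\le N^4$ choices of these data. Thus each move lies on at most $2N^4$ routes. Cauchy--Schwarz along the routes gives $\cK(h)\le2n\cdot2N^4\cdot q\,\cE(h)\le N^6\cE(h)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:C}]
Take $h=h_t$. Since $(1-\mathrm e^{-x})^2\le x$ for $x\ge0$, the spectral theorem gives $\|h-g\|^2\le t\,\cE(g)\le N\cE(g)$. By \eqref{eq:B} and Lemma~\ref{lem:leak},
\[
 \frac{\mathrm d}{\mathrm ds}\cE(h_s)=-2\|L_\cH h_s\|^2=-2\|Lh_s\|^2+2\|\one_{\Omega\setminus\cH}Lh_s\|^2
 \le-2\gamma\,\cE(h_s)+2N^{-98}\|g\|^2.
\]
Therefore $\cE(h)\le(N\mathrm e^{-2\gamma t}+2tN^{-98})\|g\|^2\le N^{-60}\|g\|^2$. Lemma~\ref{lem:route} completes the proof.
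\end{proof}

\appendix
\section{The Poincar\'e inequality for matchings}\label{app:md}

We use three known results. Let $\nu$ be a monomer--dimer law on a simple graph with $m$ edges and activities in $(0,\Theta]$. Let $X$ be its vector of edge indicators.

\begin{enumerate}[label=(\arabic*)]
\item There is an absolute constant $C_0\ge1$ with $\Cov(X)\preceq C_0(1+\Theta)^2\diag(\Ex X_e)$. This is the case $b=1$ of~\cite[Theorem~4]{CCZ26}, in covariance form. In that case the bound does not involve the smallest activity.

\item Let $0<s<1$. Suppose that for every matching $I$, the matrix indexed by the edges addable to $I$ with entries
\[
 s\lambda_e\one_{\{e=e'\}}+\lambda_e\lambda_{e'}\one_{\{e\cap e'\ne\varnothing\}}
\]
is positive semidefinite. Then $\Var_\nu(F)\le\cD_\nu(F)/(1-s)$ for all $F$. This is~\cite[Theorem~1.9]{CCCYZ25}, in the form of~\cite[Theorem~1.2]{GJMPPS26}, specialized to matchings.

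\item Suppose that $c:(0,1)\to[0,\infty)$ is measurable and has the following property. After conditioning $\nu$ on containing any given matching and multiplying the remaining activities by $x\in(0,1)$, we have $\Cov(X)\preceq c(x)\diag(\Ex X_e)$. If the integral below is finite, heat-bath Glauber dynamics for $\nu$ has spectral gap at least
\[
 \frac1{(1+\Theta)m}\exp\Bigl(-\int_0^1\frac{c(x)-1}x\,\mathrm dx\Bigr).
\]
See~\cite[Theorem~1.16 and Lemma~1.18]{CCCYZ25} or~\cite[Theorem~10]{CCZ26}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:md}]
For simple graphs, we repeat the deduction in~\cite[Appendix~B]{CCZ26}. If $B$ is the vertex--edge incidence matrix, then $(\one_{\{e\cap e'\ne\varnothing\}})=B^\top B-\mathrm{Id}\succeq-\mathrm{Id}$. So the hypothesis of (2) holds whenever all activities are at most $s$. For linear $F$, its conclusion reads $\Cov(X)\preceq(1-s)^{-1}\diag(\Ex X_e)$.

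The conditioned laws in (3) are monomer--dimer laws on subgraphs. We may therefore take $c(x)=(1-x\Theta)^{-1}$ when $x\Theta\le1/2$, and $c(x)=C_0(1+\Theta)^2$ otherwise. The integral is then at most $2C_0\Theta(1+\Theta)^2$. The Dirichlet form of heat-bath dynamics is at most $\cD_\nu(F)/m$, so (3) gives $\Var_\nu(F)\le A_0(\Theta)\cD_\nu(F)$.

For a multigraph, let $\bar I$ be the set of parallel classes met by $I$. It follows the monomer--dimer law on the underlying simple graph, with the activities in each class added together. Given $\bar I$, the representatives of the classes are independent. Put $\bar F=\Ex[F\mid\bar I]$. By the simple case and Jensen's inequality,
\[
 \Var(\bar F)\le A_0\cD(\bar F)\le A_0\cD_\nu(F).
\]
Since $F(I-e)$ does not depend on the representative $e$ of its class, the Efron--Stein inequality gives $\Ex\Var(F\mid\bar I)\le\cD_\nu(F)$. The law of total variance proves the theorem with $A=A_0+1$.
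\end{proof}

\section{Sampling and counting}\label{app:cor}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $t$ as in Section~\ref{sec:smoothing}. In this proof we normalize inner products and the form $\cK$ by $|\Omega|$; all earlier inequalities are unaffected. By \eqref{eq:A} with $f=1$, a uniform coloring lies outside $\cG$ with probability at most $N^{-100}$.

(i) Let $\rho\le N^{10}$ be the initial density, and put $g=\one_\cG\rho$. Then $g$ has mass at least $1-N^{-90}$, and $\|g\|\le N^5$. The function $h_s$ is the density of the process started from $g$ and killed on leaving $\cH$. In particular, it is at most the true density at time $s$. By Lemma~\ref{lem:leak}, it loses mass at rate
\[
 |\langle\one_{\Omega\setminus\cH},Lh_s\rangle|\le N^{-44},
\]
so $h_t$ has mass at least $1-N^{-42}$. By \eqref{eq:C} and $\kappa(G)>N^{-6}$, the variance of $h_t$ is at most $N^6\cdot N^{-54}\cdot N^{10}=N^{-38}$. The true law at time $t$ is therefore within $N^{-42}+N^{-19}\le N^{-18}$ of uniform.

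(ii) Let $G_i$ consist of the first $i$ edges, and let the $i$th edge have ends $u,v$. Each $G_i$ satisfies \eqref{eq:hyp}, and
\begin{equation}\label{eq:ratio}
 \frac{|\Omega(G_i)|}{|\Omega(G_{i-1})|}=\Ex W_{uv}\in[\delta q/2,\,q],
\end{equation}
where the expectation is over a uniform coloring of $G_{i-1}$. Such a coloring extends to $G_i$ with probability at least $1-N^{-100}$. Conditionally on this, a uniform extension has density at most $2q$ relative to the uniform law on $\Omega(G_i)$. By (i), each stage adds at most $2N^{-18}$ to the total variation error, and $2m\le N$. Each stage makes at most $mt$ proposals in expectation.

(iii) Part (ii) supplies a starting coloring of each $G_i$ with high probability. From it, Theorem~\ref{thm:main} produces samples of any desired accuracy. Since $0\le W_{uv}\le q$, polynomially many samples estimate each ratio in \eqref{eq:ratio} to relative error $\xi/(4m)$, with failure probability at most $1/(8m)$. Multiplying the $m$ estimates gives the result.
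\end{proof}

\end{document}
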